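\documentclass{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
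\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}

\title[Hyperplane restriction and the genus of space curves]{A hyperplane restriction theorem for canonical modules and applications to the genus of space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Halphen's problem asks for the largest genus of a smooth connected curve of degree $d$ in $\mathbb{P}^3_{\mathbb{C}}$ which lies on no surface of degree less than $s$. In the intermediate range $(s^2+4s+6)/3\leq d\leq s(s-1)$, Hartshorne and Hirschowitz constructed curves of large genus and conjectured that they are extremal. We prove an estimate of the type of Green's hyperplane restriction theorem for the canonical module of a space curve. As an application we prove the Hartshorne--Hirschowitz conjecture for all $d$ and $s$. The upper bound holds for the arithmetic genus of every integral curve.
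\end{abstract}

\maketitle

\section*{Introduction}

Let $C\subset\PP^3$ be an integral curve of degree $d$ over the complex numbers. The classical way to control the genus of $C$ is to compare its Hilbert function with that of a general plane section. For arbitrary standard graded algebras, the sharp form of this comparison is Green's hyperplane restriction theorem \cite{Gr1}. Caviglia \cite{Ca} showed that the linear forms violating Green's estimate lie in finitely many proper linear subspaces. For coordinate rings of integral curves one expects much stronger restrictions, and the basic question about them goes back to Halphen \cite{Hal}: what is the maximal genus $G(d,s)$ of a smooth connected curve of degree $d$ which is not contained in any surface of degree less than $s$?

The problem is traditionally divided into three ranges. When $d>s(s-1)$, called range C, it was solved by Gruson and Peskine \cite{GP1}. When $(s^2+4s+6)/6\leq d<(s^2+4s+6)/3$, called range A, Clifford's theorem gives
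\[
G(d,s)\leq d(s-1)+1-\binom{s+2}{3},
\]
and Ballico and Ellia \cite{BE} proved that equality holds for all sufficiently large $s$. In the remaining range B the upper bound has been missing. Hartshorne and Hirschowitz \cite{HH} constructed curves of large genus throughout this range and conjectured that their genus is $G(d,s)$.

The conjecture divides range B into intervals, indexed by an integer $f$ with $s-1\leq f\leq 2s-6$ (see Section \ref{Section2}). It was proved for $f=s-1,s$ by Hartshorne \cite{Ha3}, for $f=2s-6$ by Gruson and Peskine \cite{GP3}, for $f=2s-7$ by Ellia \cite{El}, and for $f=2s-8,2s-9$ by Ellia and Strano \cite{ES}. Macr\`i and Schmidt \cite{MS} obtained further cases under a hypothesis on the walls for the ideal sheaf of $C$ in tilt stability. As far as we know, unconditional results for all curves were confined to a bounded number of intervals at the two ends of the range.

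In this paper we prove the conjecture in general, see Corollary \ref{HHconj}. It follows from Theorem \ref{MAIN}, which is a sharp bound for $h^1(\cO_C(s-1))$. Together with \cite{GP1} and \cite{BE}, this completes the determination of $G(d,s)$ in the three ranges for all sufficiently large $s$.

The following observation explains the shape of the answer. The conjectured maximum of
\[
h^1(\cO_C(s-1))=h^0(\omega_C(1-s))
\]
is the dimension of a lex-segment space of forms in four variables. If all the sections of $\omega_C(1-s)$ were multiples of a single section of a lower twist, Green's theorem would apply to them, and that section would define a rank two reflexive sheaf of the kind studied in \cite{Ha3}. The difficulty is that a curve of large genus has no a priori reason to carry such a section.

In the first half of the paper we therefore use all the sections of $\omega_C(1-s)$ at once. They define a reflexive sheaf of large rank, whose restriction to the generic plane we cut along its Harder--Narasimhan filtration at slope $3$. The part of small slope accounts for the relations of low degree among the sections. It leads to Theorem \ref{restriction}, which is Green's estimate corrected by the Euler characteristic of the part of large slope. In the second half we bound this correction. Bogomolov's inequality is enough unless the filtration begins with a bundle of rank two followed by a gap. In that case the bundle extends to $\PP^3$, and a theorem of Hartshorne applies.

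Extensions built from a whole space of sections are familiar from the work of Lazarsfeld \cite{Laz}, and Harder--Narasimhan filtrations are used to count sections, for instance, in \cite{Fe}. Stability methods were brought to Halphen's problem in \cite{MS}. Lemma \ref{descent} is the usual Grauert--M\"ulich argument, and the proof of Proposition \ref{growth}(iii) adapts the usual argument for the Hilbert function of points in uniform position.

\section{A Hyperplane Restriction Theorem}\label{Section1}

For integers $0\leq u\leq p$ we set
\[
\lambda(p,u)=\binom{p+2}{3}+\binom{u+1}{2}.
\]
In $\CC[X_1,\dots,X_4]$ this is the dimension of the component of degree $p$ of the lex-segment ideal $(X_1,X_2^{p-u+1})$. The next monomial in the lexicographic order is $X_2^{p-u}X_3^u$. Hence Green's theorem \cite{Gr1} contains the following statement.

\begin{theorem*}[Green]
If $U$ is a space of forms of degree $p$ in four variables and $\dim U>\lambda(p,u)$, then the restriction of $U$ to a general plane has dimension greater than $\binom{p+1}{2}+u$.
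\end{theorem*}

Our goal in this section is an analogue for $U=H^0(\omega_C(1-s))$. We first isolate the numerical property responsible for the estimate.

\begin{definition}\label{KEY}
Let $v_0\geq v_1\geq\cdots$ be a sequence of integers which is eventually zero, and let $w_j=v_j-v_{j+1}$. We say that the sequence has property \textbf{(D,$p$)} if
\[
w_{j+1}\leq\max\{w_j-1,0\}\qquad\text{whenever } w_j\leq p.
\]
\end{definition}

\begin{lemma}\label{numerical}
Let $0\leq u\leq p$. If $(v_j)$ has property \textbf{(D,$p$)} and $\sum_{j\geq0}v_j>\lambda(p,u)$, then $v_0>\binom{p+1}{2}+u$.
\end{lemma}
\begin{proof}
We assume $v_0\leq\binom{p+1}{2}+u$ and show that $\sum v_j\leq\lambda(p,u)$, by induction on $p$. The case $p=0$ is clear. Let $p\geq1$ and $u'=\max\{u-1,0\}$. If $w_0\geq p+1$, then $v_1\leq\binom p2+u-1$. If $w_0\leq p$, then
\[
v_1=\sum_{j\geq1}w_j\leq(p-1)+\dots+1=\binom p2.
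\]
In both cases $v_1\leq\binom p2+u'$. The sequence $(v_j)_{j\geq1}$ has property \textbf{(D,$p-1$)}, and therefore
\[
\sum_{j\geq0}v_j\leq\binom{p+1}{2}+u+\lambda(p-1,u')=\lambda(p,u).\qedhere
\]
\end{proof}

We need two classical facts about a general plane section $\Gamma$ of an integral curve $C\subset\PP^3$ of degree $d$. Let $\sigma$ be the least degree of a plane curve containing $\Gamma$, and let $\Delta h_\Gamma$ be the first difference of the Hilbert function of $\Gamma$.

\begin{theorem*}[Laudal \cite{La}, Gruson--Peskine \cite{GP1}, \cite{GP2}, Harris \cite{Harris}]
\leavevmode
\begin{enumerate}
\item[(a)] If $\Gamma$ lies on a plane curve of degree $p$ and $d>p^2+1$, then $C$ lies on a surface of degree $p$.
\item[(b)] One has $\Delta h_\Gamma(t)=t+1$ for $0\leq t<\sigma$. If $t\geq\sigma$ and $\Delta h_\Gamma(t)<\sigma$, then $\Delta h_\Gamma(t+1)\leq\max\{\Delta h_\Gamma(t)-1,0\}$.
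\end{enumerate}
\end{theorem*}
We refer to (a) as Laudal's lemma, and to (b) by saying that $\Gamma$ is of decreasing type.

It will be convenient to work with the generic plane. Let $\Phi\subset\PP^3\times\check\PP^3$ be the incidence variety, let $K$ be the function field of $\check\PP^3$, and let $H\cong\PP^2_K$ be the generic fiber of $\Phi\to\check\PP^3$. The map $H\to\PP^3$ is flat and dominant, and its image contains no closed point. From now on $\Gamma$ denotes the inverse image of $C$ in $H$. It has the Hilbert function of a general plane section. Since the inverse image of $C$ in $\Phi$ is integral, $\Gamma$ is a \emph{single reduced closed point} of $H$, of degree $d$ over $K$. On $H$, cohomology and lengths are measured over $K$, and semistability always means slope semistability.

For the rest of the section we fix $s\geq4$ and assume that
\[
H^0(\cI_C(s-1))=0\qquad\text{and}\qquad m:=h^1(\cO_C(s-1))>0.
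\]
Let $\cL=\omega_C(1-s)=\sExt^1(\cI_C(s+3),\cO_{\PP^3})$ and
\[
U=H^0(\cL)=\Ext^1(\cI_C(s+3),\cO_{\PP^3}),
\]
so that $\dim U=m$. Consider the universal extension
\begin{equation}\label{universal}
0\to U^*\otimes\cO_{\PP^3}\to\EE\to\cI_C(s+3)\to0.
\end{equation}
The sheaf $\sExt^1(\EE,\cO_{\PP^3})$ is the cokernel of the evaluation map $U\otimes\cO_{\PP^3}\to\cL$. It has finite support, because $\cL$ is torsion-free of rank one on $C$ and $U\neq0$. As $\EE$ locally has projective dimension at most one, it follows that $\EE$ is locally free outside a finite set and is reflexive. Moreover
\begin{equation}\label{nosections}
H^0(\EE(-4))=0.
\end{equation}
The pullback $\cE$ of $\EE$ to $H$ is a vector bundle of rank $m+1$, and it fits in an exact sequence
\begin{equation}\label{dual}
0\to\cO_H(-s-3)\to\cE^\vee\to U\otimes\cO_H\to\cL_\Gamma\to0.
\end{equation}

\begin{definition}\label{defF}
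We denote by $\cF\subseteq\cE$ the term of the Harder--Narasimhan filtration such that the slopes of the factors of $\cF$ are at least $3$, and those of $\cQ=\cE/\cF$ are less than $3$. We write $r$ for the rank of $\cF$ and $z$ for its degree.
\end{definition}

The sheaf $\cF$ is locally free, being saturated in a vector bundle on a smooth surface. Suppose that $\cF\neq0$. Since $\Hom(\cF,\cO_H)=0$, the map $\cF\to\cI_\Gamma(s+3)$ is not zero, and so the composition $\cO_H(-s-3)\to\cE^\vee\to\cF^\vee$ is injective. We can then define a sheaf $\cN$ by the exact sequence
\begin{equation}\label{defN}
0\to\cE^\vee\to(U\otimes\cO_H)\oplus\cF^\vee\to\cN\to0.
\end{equation}
It has rank $r-1$ and degree $s+3-z$. It has no non-zero subsheaf of finite length, since it is resolved by two vector bundles. Projecting the middle term of \eqref{defN} onto its two summands gives the exact sequences
\begin{gather}
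0\to\cO_H(-s-3)\to\cF^\vee\to\cN\to\cL_\Gamma\to0,\label{first}\\
0\to\cQ^\vee\to U\otimes\cO_H\to\cN\to\sExt^1(\cQ,\cO_H)\to0.\label{second}
\end{gather}
The last term of \eqref{second} has finite length, and the composition $U\otimes\cO_H\to\cN\to\cL_\Gamma$ is the evaluation map. The sheaf $\cN$ plays the role that $\cO_H(p)$ has in Green's theorem.

\begin{proposition}\label{growth}
Suppose that $\cF\neq0$, and set $v_j=h^0(\cN(-j))$ for $j\geq0$.
\begin{enumerate}
\item[(i)] The maps $H^0(\cN(-j))\to H^0(\cL_\Gamma(-j))$ are injective for $j\geq0$, and $m\leq\sum_{j\geq0}v_j$.
\item[(ii)] One has $v_0\leq d+\chi(\cF(-3))-\binom{s+2}{2}$.
\item[(iii)] If $\Gamma$ lies on no curve of degree at most $p$, then $(v_j)$ has property \textbf{(D,$p$)}.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $\cC=\cF^\vee/\cO_H(-s-3)$, which is the kernel of $\cN\to\cL_\Gamma$. For $j\geq0$ we have $H^0(\cF^\vee(-j))=0$. Hence $H^0(\cC(-j))=0$, and this gives the injectivity.

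Let $V_j$ be the image of the restriction map $H^0(\cL(-j))\otimes_\CC K\to H^0(\cL_\Gamma(-j))$. Its kernel is the product of $H^0(\cL(-j-1))\otimes_\CC K$ with the equation of $H$, and thus $m=\sum_{j\geq0}\dim V_j$. It is enough to prove that every element of $V_j$ lifts to $H^0(\cN(-j))$.

This is clear for $j=0$. Let $j\geq1$ and $\eta\in V_j$. The product of $\eta$ with any linear form belongs to $V_{j-1}$, so it lifts by induction. Therefore the obstruction to lifting $\eta$, which lies in $H^1(\cC(-j))$, is annihilated by all linear forms. By the Euler sequence
\[
0\to\cC(-j)\to\cC(1-j)^{\oplus3}\to\cC\otimes T_H(-j)\to0,
\]
the obstruction comes from $H^0(\cC\otimes T_H(-j))$. This group vanishes. Indeed $\Hom(\cF,T_H(-j))=0$, because $T_H(-j)$ is stable of slope $\frac32-j<3$, and $H^1(T_H(-j-s-3))=0$, because $-j-s-3\neq-3$.

(ii) The slopes of $\cQ^{\vee\vee}$ are less than $3$, so $H^2(\cQ^\vee)=H^0(\cQ^{\vee\vee}(-3))^*=0$. From \eqref{second} we get $H^1(\cN)=0$. Hence $v_0\leq\chi(\cN)$, and by \eqref{first} and Serre duality
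\[
\chi(\cN)=\chi(\cF^\vee)-\chi(\cO_H(-s-3))+d=\chi(\cF(-3))-\binom{s+2}{2}+d.
\]

(iii) Since $\cN$ has no subsheaf of finite length, $v_j=0$ for large $j$. Let $\cA_j\subseteq\cN$ be the image of $H^0(\cN(-j))\otimes\cO_H(j)\to\cN$. Choose a line $\ell\subset H$, defined over the infinite field $K$, which contains no associated point of $\cN$ or of any $\cN/\cA_j$. Let $W_j$ be the image of $H^0(\cN(-j))$ in $H^0(\cN_\ell(-j))$. Then $\dim W_j=v_j-v_{j+1}=w_j$.

Choose coordinates $x,y$ on $\ell$ such that $x$ is a non-zerodivisor on $\cN_\ell$. From $xW_{j+1}+yW_{j+1}\subseteq W_j$ we get $w_{j+1}\leq w_j$. It remains to show that $w_{j+1}=w_j>0$ implies $w_j>p$.

In that case $yW_{j+1}\subseteq xW_{j+1}$. On the affine line $x\neq0$, the space $W_{j+1}$ is thus a $K[y/x]$-submodule of the sections of $\cN_\ell$. Consequently it generates a subsheaf of $\cN_\ell$ of finite length $w_j$. By the choice of $\ell$, this subsheaf is $(\cA_{j+1})_\ell$. So $\cA_{j+1}$ is a non-zero torsion sheaf without subsheaves of finite length, and its support is a curve of degree at most $w_j$. By (i) the map $\cA_{j+1}\to\cL_\Gamma$ is not zero. As $\Gamma$ is a single point, it lies on this curve, and therefore $w_j>p$.
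\end{proof}

We can now prove the restriction theorem. Its first part is Green's estimate with a correction term, and its second part will be used to control that term.

\begin{theorem}[Hyperplane Restriction]\label{restriction}
Let $0\leq u\leq p\leq s-4$. Assume that $m>\lambda(p,u)$ and that $\Gamma$ lies on no curve of degree at most $p$. Then
\begin{equation}\label{estimate}
d+\chi(\cF(-3))-\binom{s+2}{2}>\binom{p+1}{2}+u,
\end{equation}
and the degree $z$ and the rank $r$ of $\cF$ satisfy
\begin{equation}\label{degree}
z\leq s+3-p+\frac r3.
\end{equation}
\end{theorem}
\begin{proof}
Suppose first that $\cF=0$, so that \eqref{degree} is trivial. We have $H^0(\cI_\Gamma(s))=H^0(\cE(-3))=0$. Set $v_j=h^1(\cI_\Gamma(s+j))$. Then $v_0=d-\binom{s+2}{2}$ and $v_j-v_{j+1}=\Delta h_\Gamma(s+j+1)$. Since $\sigma>s>p$ and $\Gamma$ is of decreasing type, $(v_j)$ has property \textbf{(D,$p$)}. The restriction sequence for $\Gamma\subset C$ gives
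\[
h^1(\cO_C(s+j-1))-h^1(\cO_C(s+j))\leq v_j,
\]
hence $m\leq\sum v_j$. Now \eqref{estimate} follows from Lemma \ref{numerical}.

When $\cF\neq0$, inequality \eqref{estimate} follows from Proposition \ref{growth} and Lemma \ref{numerical}. To prove \eqref{degree}, let $c=s+3-z$ be the degree of $\cN$. We must show that $r\geq3(p-c)$, so we may assume that $c<p$.

Let $\cT$ be the torsion subsheaf of $\cN$, and let $\cN'=\cN/\cT$. By \eqref{second}, $\cN'$ is generated by its sections outside a finite set. Its restriction to a general line $\ell$ is therefore $\bigoplus_{i=1}^{r-1}\cO_\ell(a_i)$, with
\[
a_i\geq0\qquad\text{and}\qquad\sum a_i+c_1(\cT)=c.
\]
In particular $c\geq0$, and the support of $\cT$ is empty or a curve of degree less than $p$. It does not contain $\Gamma$, so $\cT\to\cL_\Gamma$ is zero. By Proposition \ref{growth}(i) we have $H^0(\cT(-j))=0$ for $j\geq0$, and
\[
m\leq\sum_{j\geq0}h^0(\cN'(-j))\leq\sum_{j\geq0}(j+1)\,h^0(\cN'_\ell(-j))=\sum_{i=1}^{r-1}\binom{a_i+3}{3}.
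\]
The function $a\mapsto\binom{a+3}{3}-1$ is superadditive on the non-negative integers, so the last sum is at most $\binom{c+3}{3}+r-2$. Since $m>\binom{p+2}{3}$, we obtain
\[
r\geq3+\binom{p+2}{3}-\binom{c+3}{3}=3+\sum_{i=c+1}^{p-1}\binom{i+2}{2}\geq3+3(p-1-c)=3(p-c).\qedhere
\]
\end{proof}

\section{Halphen's Problem in the Intermediate Range}\label{Section2}

For an integer $t\geq7$ we set
\[
\tau(t)=\left\lfloor\frac{(t-2)(t-3)}{6}\right\rfloor\quad\text{if }t\neq9,11,\qquad\tau(9)=6,\qquad\tau(11)=11.
\]
The function $\tau$ is increasing and $\tau(7)=3$. Moreover $\tau(t)\leq(t-2)(t-3)/6$, and every integer strictly smaller than $(t-2)(t-3)/6$ is at most $\tau(t)$. This function arises from the following result, see \cite[Theorem 0.1]{Ha2} and \cite[Theorem 1.1]{Ha3}.

\begin{theorem*}[Hartshorne]
Let $\mathbb G$ be a rank two reflexive sheaf on $\PP^3$ with $c_1\geq-1$ and $H^0(\mathbb G)=0$. Then $c_2\geq(c_1^2+2c_1+3)/3$, and the inequality is strict when $c_1=1$ or $c_1=3$.
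\end{theorem*}

By Riemann--Roch, $\chi(\mathbb G_H(1))=(c_1^2+5c_1+12)/2-c_2$. Taking $\mathbb G=\FF(-4)$, we see that every rank two reflexive sheaf $\FF$ on $\PP^3$ with $c_1(\FF)=t\geq7$ and $H^0(\FF(-4))=0$ satisfies
\begin{equation}\label{Hartshorne}
\chi(\FF_H(-3))\leq\tau(t).
\end{equation}

We also use two standard facts about semistable torsion-free sheaves on $H$, see \cite[Theorems 3.1.4 and 3.4.1]{HL}. They are valid over $K$ because semistability is unaffected by field extensions. First, tensoring with a semistable vector bundle preserves semistability. Second, Bogomolov's inequality says that a semistable sheaf $\cG$ of rank $\rho$ and slope $\mu$ satisfies
\begin{equation}\label{Bogomolov}
\chi(\cG(-3))\leq\rho\,\frac{(\mu-1)(\mu-2)}{2}.
\end{equation}

We keep the notation of Section \ref{Section1}. Let $\mu_1\geq\mu_2\geq\dots\geq\mu_{m+1}$ be the slopes of the Harder--Narasimhan factors of $\cE$, each repeated as many times as the rank of the factor. Thus $r$ is the number of indices $i$ with $\mu_i\geq3$, and $z=\mu_1+\dots+\mu_r$.

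\begin{lemma}\label{descent}
If $\mu_i-\mu_{i+1}>\frac12$, then the term $\cF'$ of rank $i$ of the Harder--Narasimhan filtration of $\cE$ is the pullback of a reflexive subsheaf of $\EE$.
\end{lemma}
\begin{proof}
The pullback of $\EE$ to $\Phi$ has a canonical connection along the fibers of $\Phi\to\PP^3$, and $\Omega_{\Phi/\PP^3}|_H\cong T_H(-1)$. The connection induces an $\cO_H$-linear map
\[
\cF'\to(\cE/\cF')\otimes T_H(-1).
\]
The slopes of the source are at least $\mu_i$ and those of the target are at most $\mu_{i+1}+\frac12$, so the map is zero.

Hence the generic stalk of $\cF'$ is stable under all derivations of $\CC(\Phi)$ over $\CC(\PP^3)$, and the ratios of its Pl\"ucker coordinates are killed by these derivations. As the field extension is purely transcendental, the stalk is defined over $\CC(\PP^3)$. It determines a saturated subsheaf of $\EE$, which is reflexive because $\EE$ is. By flatness, the pullback of this subsheaf is saturated in $\cE$, so it equals $\cF'$.
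\end{proof}

\begin{proposition}\label{correction}
Let $t\geq7$ be an integer such that $z\leq t+r/3$. Then $\chi(\cF(-3))\leq\tau(t)$.
\end{proposition}
\begin{proof}
Write $\chi=\chi(\cF(-3))$. We may assume that $\cF\neq0$. By \eqref{Bogomolov},
\begin{equation}\label{sum}
\chi\leq\frac12\sum_{i=1}^r(\mu_i-1)(\mu_i-2).
\end{equation}
There are three cases to consider.

\emph{Case 1: $r\geq3$ and $\mu_3\geq\mu_1-\frac12$.} We have
\[
3\mu_1-1\leq\mu_1+\mu_2+\mu_3\leq z-3(r-3)\leq t+1,
\]
so $\mu_1-2\leq(t-4)/3$. Also $\sum_{i\leq r}(\mu_i-1)=z-r\leq t-2$. Thus \eqref{sum} gives
\[
\chi\leq\frac{(t-2)(t-4)}{6}<\frac{(t-2)(t-3)}{6},
\]
and therefore $\chi\leq\tau(t)$.

\emph{Case 2: $r\leq2$ and $\mu_1=3$.} Here \eqref{sum} gives $\chi\leq2<\tau(t)$.

\emph{Case 3: neither of the above holds.} Then $\mu_1>3$, and the first term $\cF_1$ of the Harder--Narasimhan filtration has rank at most two. In particular $\mu_1\geq\frac72$. Since we are not in Case 1, either $\cE$ has rank two or $\mu_3<\mu_1-\frac12$.

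We claim that $\cF_1$ has rank two. Otherwise $\mu_1$ is an integer and $\mu_1\geq4$. By \eqref{nosections}, $\EE$ has no subsheaf isomorphic to $\cO_{\PP^3}(\mu_1)$, so Lemma \ref{descent} yields $\mu_1-\frac12\leq\mu_2<\mu_1$. Then $\mu_2$ is not an integer, the second factor has rank at least two, and $\mu_3=\mu_2\geq\mu_1-\frac12$. This is a contradiction.

It follows that $\cF_1$ is the pullback of a rank two reflexive subsheaf $\FF\subseteq\EE$: we take $\FF=\EE$ if $\cE$ has rank two, and otherwise we apply Lemma \ref{descent}. Let $t_1=c_1(\FF)=2\mu_1\geq7$. By \eqref{nosections} and \eqref{Hartshorne},
\[
\chi(\cF_1(-3))\leq\tau(t_1).
\]
If $r=2$, then $\cF=\cF_1$ and $t_1=z\leq t$, and we are done.

If $r\geq3$, set $b=\sum_{i=3}^r(\mu_i-1)>0$. Since $r/3\leq r-2$, we have $t\geq z-(r-2)=t_1+b$. We apply \eqref{Bogomolov} to the factors of $\cF/\cF_1$, whose slopes are less than $t_1/2$, and obtain
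\begin{align*}
\chi&\leq\frac{(t_1-2)(t_1-3)}{6}+b\,\frac{t_1-4}{4}
<\frac{(t_1-2)(t_1-3)}{6}+b\,\frac{2t_1+b-5}{6}\\
&=\frac{(t_1+b-2)(t_1+b-3)}{6}\leq\frac{(t-2)(t-3)}{6}.
\end{align*}
Hence $\chi\leq\tau(t)$.
\end{proof}

Combining Theorem \ref{restriction} with Proposition \ref{correction} gives our main result.

\begin{theorem}\label{MAIN}
Let $C\subset\PP^3_\CC$ be an integral curve of degree $d$ which lies on no surface of degree less than $s$, and let $0\leq u\leq p\leq s-4$ be integers. If
\[
d\leq\binom{s+2}{2}+\binom{p+1}{2}-\tau(s+3-p)+u,
\]
then
\[
h^1(\cO_C(s-1))\leq\binom{p+2}{3}+\binom{u+1}{2}.
\]
\end{theorem}
\begin{proof}
We prove the contrapositive by induction on $p$. Assume that $m=h^1(\cO_C(s-1))>\lambda(p,u)$.

We first check that $\Gamma$ lies on no curve of degree at most $p$. This is clear when $p=0$. When $p\geq1$ we have $m>\lambda(p-1,0)$, so by induction
\[
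d>\binom{s+2}{2}+\binom p2-\frac{(s+2-p)(s+1-p)}{6}
=\frac{s^2+s(p-1)+(p-1)^2+4s+2p+1}{3}.
\]
As $s\geq p+4$, the right hand side exceeds $p^2+1$. Since $C$ lies on no surface of degree $p$, the assertion follows from Laudal's lemma.

We can therefore apply Theorem \ref{restriction}. By \eqref{degree}, the integer $t=s+3-p\geq7$ satisfies the hypothesis of Proposition \ref{correction}, so $\chi(\cF(-3))\leq\tau(s+3-p)$. Then \eqref{estimate} gives
\[
d>\binom{s+2}{2}+\binom{p+1}{2}-\tau(s+3-p)+u.\qedhere
\]
\end{proof}

\begin{example}
Let $s\geq5$ and let $C$ be the zero locus of a general section of $N(s-1)$, where $N$ is a null-correlation bundle. Then $d=s^2-2s+2$, $\omega_C=\cO_C(2s-6)$ and $H^0(\cI_C(s-1))=0$. For $u=p=s-5$ we have
\[
h^1(\cO_C(s-1))=h^0(\cO_C(s-5))\geq\binom{p+3}{3}>\lambda(p,p),
\]
and $d$ exceeds the bound in Theorem \ref{MAIN} by exactly one.
\end{example}

We now recall the conjecture of \cite{HH}, in the notation of \cite{MS}. Let $\delta(c)=3$ for $c=1,3$, let $\delta(c)=1$ for $c\equiv2\pmod3$, and let $\delta(c)=0$ otherwise. For $s\geq5$ set
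\begin{align*}
A(s,f)&=\tfrac13\bigl(s^2-sf+f^2-2s+7f+12+\delta(2s-f-6)\bigr),\\
B(s,f)&=\tfrac13\bigl(s^2-sf+f^2+6f+11+\delta(2s-f-7)\bigr).
\end{align*}
As $f$ goes from $s-1$ to $2s-5$, the integer $A(s,f)$ increases from $(s^2+4s+6+\delta(s-5))/3$ to $s(s-1)+1$. For $s-1\leq f\leq2s-6$ and $A(s,f)\leq d<A(s,f+1)$ define
\[
G_B(d,s)=d(s-1)+1-\binom{s+2}{3}+\binom{f-s+4}{3}+\binom{u+1}{2},\qquad u=\max\{0,\,d-B(s,f)\}.
\]
For all such $d$ and $s$, Hartshorne and Hirschowitz \cite{HH} constructed a smooth connected curve of degree $d$ and genus $G_B(d,s)$ which lies on no surface of degree less than $s$. They conjectured that $G(d,s)=G_B(d,s)$.

\begin{corollary}[The Hartshorne--Hirschowitz conjecture]\label{HHconj}
Let $s\geq5$ and $A(s,s-1)\leq d\leq s(s-1)$. Every integral curve $C\subset\PP^3_\CC$ of degree $d$ which lies on no surface of degree less than $s$ has arithmetic genus
\[
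p_a(C)\leq G_B(d,s)-h^1(\cI_C(s-1)).
\]
In particular $G(d,s)=G_B(d,s)$, and every curve of maximal genus satisfies $H^1(\cI_C(s-1))=0$.
\end{corollary}
\begin{proof}
Choose $f$ with $A(s,f)\leq d<A(s,f+1)$ and set $p=f-s+2$, so that $1\leq p\leq s-4$. For $t\geq7$ we have $\tau(t)=(t-2)(t-3)/6-\delta(t-8)/3$. Substituting in the definitions, we find
\[
B(s,f)=\binom{s+2}{2}+\binom{p+1}{2}-\tau(s+3-p)\qquad\text{and}\qquad A(s,f+1)=B(s,f)+p+1.
\]
Thus $u=\max\{0,d-B(s,f)\}$ satisfies $0\leq u\leq p$ and $d\leq B(s,f)+u$. By Theorem \ref{MAIN},
\[
h^1(\cO_C(s-1))\leq\binom{f-s+4}{3}+\binom{u+1}{2}.
\]
Since $H^0(\cI_C(s-1))=0$, we have $h^0(\cO_C(s-1))=\binom{s+2}{3}+h^1(\cI_C(s-1))$. Riemann--Roch then gives
\[
p_a(C)=d(s-1)+1-\binom{s+2}{3}-h^1(\cI_C(s-1))+h^1(\cO_C(s-1)),
\]
and the inequality follows. The curves of \cite{HH} show that the value $G_B(d,s)$ is attained.
\end{proof}

\begin{remark}
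The case $p=u=0$ of Theorem \ref{MAIN} says that $H^1(\cO_C(s-1))=0$ when $d<A(s,s-1)$. This recovers the upper bound $d(s-1)+1-\binom{s+2}{3}$ for all the degrees below those of Corollary \ref{HHconj}. Our argument gives upper bounds only, and does not address the existence of curves in range A for the values of $s$ not covered by \cite{BE}. Characteristic zero is used in Lemma \ref{descent} and in several of the quoted results.
\end{remark}

\begin{thebibliography}{GP3}

\bibitem[BE]{BE} E.~Ballico and Ph.~Ellia, \emph{The maximal genus of space curves in the range A}, preprint, 2018.

\bibitem[Ca]{Ca} G.~Caviglia, \emph{A hyperplane restriction theorem and applications to reductions of ideals}, arXiv:2104.11836.

\bibitem[El]{El} Ph.~Ellia, \emph{Sur le genre maximal des courbes gauches de degr\'e $d$ non sur une surface de degr\'e $s-1$}, J. Reine Angew. Math. \textbf{413} (1991), 78--87.

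\bibitem[ES]{ES} Ph.~Ellia and R.~Strano, \emph{Sections planes et majoration du genre des courbes gauches}, Complex projective geometry, London Math. Soc. Lecture Note Ser. 179, Cambridge Univ. Press, 1992, 157--174.

\bibitem[Fe]{Fe} S.~Feyzbakhsh, \emph{Mukai's program (reconstructing a K3 surface from a curve) via wall-crossing}, J. Reine Angew. Math. \textbf{765} (2020), 101--137.

\bibitem[Gr]{Gr1} M.~Green, \emph{Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, Lecture Notes in Math. 1389, Springer, 1989, 76--86.

\bibitem[GP1]{GP1} L.~Gruson and C.~Peskine, \emph{Genre des courbes de l'espace projectif}, Lecture Notes in Math. 687, Springer, 1978, 31--59.

\bibitem[GP2]{GP2} L.~Gruson and C.~Peskine, \emph{Section plane d'une courbe gauche: postulation}, Progr. Math. 24, Birkh\"auser, 1982, 33--35.

\bibitem[GP3]{GP3} L.~Gruson and C.~Peskine, \emph{Postulation des courbes gauches}, Lecture Notes in Math. 997, Springer, 1983, 218--227.

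\bibitem[Hal]{Hal} G.~Halphen, \emph{M\'emoire sur la classification des courbes gauches alg\'ebriques}, J. \'Ecole Polytechnique \textbf{52} (1882), 1--200.

\bibitem[Har]{Harris} J.~Harris, \emph{The genus of space curves}, Math. Ann. \textbf{249} (1980), 191--204.

\bibitem[Ha1]{Ha2} R.~Hartshorne, \emph{Stable reflexive sheaves II}, Invent. Math. \textbf{66} (1982), 165--190.

\bibitem[Ha2]{Ha3} R.~Hartshorne, \emph{Stable reflexive sheaves III}, Math. Ann. \textbf{279} (1988), 517--534.

\bibitem[HH]{HH} R.~Hartshorne and A.~Hirschowitz, \emph{Nouvelles courbes de bon genre dans l'espace projectif}, Math. Ann. \textbf{280} (1988), 353--367.

\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge Univ. Press, 2010.

\bibitem[La]{La} O.~A.~Laudal, \emph{A generalized trisecant lemma}, Lecture Notes in Math. 687, Springer, 1978, 112--149.

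\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. \textbf{23} (1986), 299--307.

\bibitem[MS]{MS} E.~Macr\`i and B.~Schmidt, \emph{Derived categories and the genus of space curves}, Algebr. Geom. \textbf{7} (2020), 153--191.

\end{thebibliography}

\end{document}
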